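# Projective space fibrations on compact Kähler manifolds with an int-amplified endomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold with an int-amplified endomorphism is, up to a finite étale cover, either a torus or generically a bundle of projective spaces, compatibly with the dynamics. In particular, a Fano manifold of Picard number one with a non-invertible surjective endomorphism is a projective space.

## 1. Introduction

We work over ℂ. A surjective endomorphism $f$ of a compact Kähler manifold $X$ is *int-amplified* if $f^*\omega-\omega$ is a Kähler class for some Kähler class $\omega$.

### Previous results

Zhong [Zh, Theorem 1.4] proved that such an $X$ is an étale quotient of a torus if $K_X$ is pseudo-effective. For terminal Kähler threefolds he constructed an equivariant minimal model program that reaches a Q-torus or a Fano variety of Picard number one [Zh, Theorem 1.5]. The projective case is due to Meng [Me]. Yoshikawa [Yo] showed that $X$ is of Fano type if it is rationally connected.

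The strongest general structure theorem is due to Matsumura and Zhong [MZ, Theorem 1.2]. It covers klt spaces of any dimension. For manifolds, it says that an étale cover of $X$ is a smooth fibration over a torus whose periodic fibres are of Fano type.

These theorems do not identify the rationally connected pieces. The basic case is a conjecture from the 1980s [HN, Conjecture 1.1]: a Fano manifold of Picard number one with a non-invertible surjective endomorphism is $\mathbb P^n$. Known cases include:

- homogeneous spaces [PS] and hypersurfaces [Be];
- threefolds [ARV, HM1] and fourfolds of index at least two [KT];
- manifolds containing a rational curve with trivial normal bundle [HM1];
- manifolds with big tangent bundle whose variety of minimal rational tangents is not dual defective [SZ];
- Galois endomorphisms [JL].

### New results

By a *$\mathbb P^r$-fibration* we mean a dominant meromorphic map $X\dashrightarrow T$ that restricts, between dense Zariski open subsets, to a proper submersion with fibres $\mathbb P^r$, where $r\ge1$. It is *$f$-invariant* if $f$ maps general fibres onto fibres.

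**Theorem A.** *Let $X$ be a compact Kähler manifold with an int-amplified endomorphism $f$. Exactly one of the following holds.*

1. *$X$ is an étale quotient of a complex torus.*
2. *An iterate of $f$ lifts to an endomorphism $f'$ of a connected finite étale cover $X'$ of $X$, and $X'$ has an $f'$-invariant $\mathbb P^r$-fibration.*

**Theorem B.** *Let $X$ be a rationally connected projective manifold with an int-amplified endomorphism $f$. For every minimal family $\mathcal M$ of rational curves on $X$, there is a $\mathbb P^r$-fibration of $X$, invariant under an iterate of $f$, such that the general members of $\mathcal M$ are lines in its fibres.*

**Corollary C.** *For $X$ as in Theorem B, the general fibre of every Mori fibre space $X\to Y$ is a projective space. In particular, a Fano manifold of Picard number one with a non-invertible surjective endomorphism is a projective space.*

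**Corollary D.** *For $X$ as in Theorem B, suppose that every effective divisor is nef. Then $X$ is a product of projective spaces. This applies whenever no nonempty proper closed subvariety is totally invariant under an iterate of $f$.*

Our results concern manifolds. We do not treat singular spaces, and we do not prove the stronger conjecture that $X$ in Theorem B is toric.

The main step, Theorem 5.1, shows that the varieties of minimal rational tangents are linear. Several ideas come from earlier work:

- Shao and Zhong [SZ] studied endomorphisms through the duals of these varieties.
- Matsumura and Zhong [MZ] transported positivity of $T_X$ along iterates. Section 4 refines that idea.
- Section 3 combines the valuations used for Okounkov bodies with differentiation of sections in the style of Ein, Lazarsfeld and Nakamaye.
- The contact order in Section 6 is modelled on the discriminantal order of Hwang and Mok [HM1].

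## 2. Standard facts

We write $\mathbb P(\mathcal E)=\operatorname{Proj}\operatorname{Sym}\mathcal E$, so points of $\mathbb P(T_X)$ are lines of covectors. The set of effective ℚ-divisors ℚ-linearly equivalent to $D$ is $|D|_{\mathbb Q}$. If $X$ is projective, $H$ is a fixed ample divisor. We put $n=\dim X$.

**(2.1) Endomorphisms.** A surjective endomorphism is finite. It is int-amplified if and only if all eigenvalues of $f^*$ on $H^{1,1}(X,\mathbb R)$ have modulus greater than one [Zh, Theorem 1.1]. In the projective case $(f^*)^{-k}\to0$ on $N^1(X)$. Hence, for any divisor $D$ and any $\varepsilon>0$, the class $\varepsilon (f^k)^*H-D$ is ample for $k\gg0$.

**(2.2) Ramification.** Near a general point of a prime divisor $P$, a finite surjective map $h$ has the form $(z,y)\mapsto(z^e,y)$, with $P=\{z=0\}$. There $dh$ identifies $T(-\log P)$ with $h^*T(-\log h(P))$. Along $P$ it preserves the *Euler line*, spanned by $z\partial_z$. This line is the kernel of $T(-\log P)|_P\to T|_P$.

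**(2.3) The rationally connected case.** A rationally connected projective manifold is simply connected. If it has an int-amplified endomorphism, it is of Fano type [Yo, Corollary 1.4]. Thus $-K_X$ is big, the Mori cone is polyhedral, and nef divisors are semiample.

**(2.4) Minimal rational curves.** A *minimal family* is an irreducible component $\mathcal M$ of the space of rational curves whose members dominate $X$ and whose members through a general point form a proper family. A general member $\gamma:\mathbb P^1\to X$ satisfies
$$\gamma^*T_X\cong\mathcal O(2)\oplus\mathcal O(1)^{r-1}\oplus\mathcal O^{n-r}$$
for some $r\ge 1$. It avoids any prescribed closed subset of codimension two, and it is transverse to any prescribed reduced divisor [Ko, II.3, IV.2].

For general $x$, the tangent directions of the members through $x$ form the *variety of minimal rational tangents* $\mathcal C_x$. It has pure dimension $r-1$, and its normalization is smooth [Ke, HM2]. Its affine tangent space at the direction of a general $\gamma$ is the fibre of the positive part of $\gamma^*T_X$ [Hw1, §1].

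**(2.5) Araujo's theorem** [Ar, Theorem 3.1]. Suppose that $\mathcal C_x$ is a union of linear subspaces for general $x$. Then there are a $\mathbb P^r$-bundle $X^\circ\to T^\circ$ and a dominant quasi-finite morphism $X^\circ\to X$ under which general lines in the fibres parametrize the general members of $\mathcal M$.

These curves have anticanonical degree $r+1$ in both spaces, so the ramification divisor misses the general fibre. After shrinking $T^\circ$, the map $X^\circ\to X$ is therefore étale.

The following observation is known; see [Hw2, §2].

**Lemma 2.6.** *If the dual variety of a component of $\mathcal C_x$ lies in a hyperplane, then that component is linear.*

*Proof.* By biduality the component is a cone. An affine chart centred at a vertex has a graded coordinate ring generated in degree one. Its normalization is positively graded and regular, hence a weighted polynomial ring. It is finite over a subring generated in degree one, so all weights equal one. The affine cone is thus the image of a vector space under a linear map. ∎

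## 3. A lemma on linear series

Let $\Gamma$ be a smooth projective variety of dimension $N$. Let $G\subset\Gamma$ be a smooth prime divisor and $S\subset G$ a prime divisor of $G$. Choose regular parameters $x_1,x_2$ of $\mathcal O_{\Gamma,S}$, with $x_1$ defining $G$. Define a valuation $\nu=(\nu_1,\nu_2)$ by
$$\nu_1(h)=\operatorname{ord}_Gh,\qquad \nu_2(h)=\operatorname{ord}_S\big((h/x_1^{\nu_1(h)})|_G\big).$$
Through local equations, $\nu$ extends to sections and to ℚ-divisors. We use the maximum norm on $\mathbb Q^2$.

**Lemma 3.1.** *Let $A$, $L$, $E$ be divisors on $\Gamma$ that are respectively ample, pseudo-effective and effective. For every integer $c\ge1$ there is a constant $c'$ with the following property. Let $t>0$ be rational, and suppose that*

*(a) $\operatorname{vol}(L+E+tA)\le c\operatorname{vol}(L+tA)$;*

*(b) $\operatorname{mult}_SD\le ct$ for every $D\in|L+tA|_{\mathbb Q}$.*

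*Then $\|\nu(D'-E)\|\le c't$ for every $D'\in|L+E+tA|_{\mathbb Q}$.*

*Proof.* The integer $m$ is always sufficiently divisible. The constants $b,b_0,b_1,b_2$ will not depend on $t$ or $m$. Put $h_m=h^0(m(L+tA))$.

*Step 1: sections that do not vanish on $S$.* Represent $L$ and $A$ by divisors whose supports do not contain $S$, and regard sections as rational functions. Complete $x_1,x_2$ to étale coordinates at the generic point of $S$. Let $\partial_1,\partial_2$ be the corresponding rational vector fields.

Choose an effective divisor $P$, not containing $S$, that bounds their poles. Let $\Sigma$ be the reduced divisor supported on $L$, $A$ and $P$. If $\operatorname{Supp}D\subset\Sigma$ and $\operatorname{div}h+D\ge0$, then $\partial_ih$ is a section of $D+P+\Sigma$. Choose a divisor $B\sim b_0A$ with $B\ge P+\Sigma$ that does not contain $S$, and put $b=1+cb_0$.

All derivatives of order at most $ctm$ of a section $h$ of $m(L+tA)$ are sections of
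$$m(L+tA)+ctmB\sim m(L+btA).$$
By (b), the map $h\mapsto\big((\partial_1^i\partial_2^jh)|_S\big)_{i+j\le ctm}$ is injective. Hence there is a subspace
$$U_m\subset H^0(m(L+btA)),\qquad \dim U_m\ge \frac{h_m}{(ctm+1)^2},$$
on which restriction to $S$ is injective. Every nonzero element of $U_m$ has $\nu=(0,0)$.

*Step 2: filling a square.* Fix sections $a_0,a_1,a_2$ of some multiple $b_1A$ with values $(0,0),(1,0),(0,1)$. The sum
$$V_m=\sum_{0\le i,j\le tm}a_0^{2tm-i-j}a_1^ia_2^j\,U_m\ \subset\ H^0\big(m(L+(b+2b_1)tA)\big)$$
is direct, because its summands have distinct values. Thus $\dim V_m\ge c^{-2}h_m$ and $\nu(V_m\setminus0)\subset[0,tm]^2$.

*Step 3: translating the square.* The divisor $L+tA$ is big, so some $U_m$ is nonzero. This gives $D_0\in|L+E+btA|_{\mathbb Q}$ with $\nu(D_0)=\nu(E)$. Adding a multiple of $\operatorname{div}a_0$ to $D'$ gives $D_1$ in the same system with $\nu(D_1)=\nu(D')$.

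Suppose that $\|\nu(D_1-D_0)\|>qt$ for a positive integer $q$. For $0\le i\le q$, let $s_i$ be a section with divisor $m\big((1-i/q)D_0+(i/q)D_1\big)$. The values of the spaces $s_iV_m$ lie in pairwise disjoint squares. Their sum is therefore direct in $H^0(m(2L+E+b_2tA))$, where $b_2=2b+2b_1$. Letting $m\to\infty$ gives
$$\frac{q+1}{c^2}\operatorname{vol}(L+tA)\le\operatorname{vol}(2L+E+b_2tA)\le b_2^N\operatorname{vol}(L+E+tA).$$
By (a), $q+1\le c^3b_2^N$. We may take $c'=c^3b_2^N$. ∎

## 4. Symmetric tensors with a prescribed leading term

Let $X$ be a projective manifold with an int-amplified endomorphism $f$. Let $g$ be an iterate of $f$, and let $R$ be a prime divisor along which $g$ has ramification index $e\ge2$. Put $\mathcal O=\mathcal O_{X,R}$, with uniformizer $z$. We consider two cases.

**Case I.** For every $k$, the map $f^k$ is unramified along some prime divisor that it maps onto $R$. Put $\mathcal F=g^*T_X$, and view $T_X$ as a subsheaf of $\mathcal F$ through $dg$. Put $\Lambda=T_X\otimes\mathcal O$. Choose $\ell\in\Lambda$ whose reduction modulo $z$ spans $\ker dg$.

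**Case II.** $g^{-1}(R)=R$. Put $\mathcal F=T_X$ and $\Lambda=T_X(-\log R)\otimes\mathcal O$. Choose $\ell\in\Lambda$ whose reduction spans the Euler line.

**Proposition 4.1.** *For every rational $t>0$ there are integers $m>0$ and $a$, and a section $\tau\in H^0(X,\operatorname{Sym}^m\mathcal F\otimes\mathcal O_X(mtH))$, such that at the generic point of $R$*
$$\tau=z^a(u\ell^m+z\tau'),\qquad u\in\mathcal O^\times,\quad\tau'\in\operatorname{Sym}^m\Lambda.\tag{4.1}$$
*In Case II we can take $a=0$.*

*Proof.* **A trace construction.** Let $p:Y\to X$ be finite and surjective, with $Y$ normal. Let $M$ be a line bundle on $Y$ with $tp^*H-M$ ample, and let $0\ne w\in H^0(Y,p^*\mathcal F\otimes M)$.

At each prime divisor $Q$ of $Y$ over $R$, the section $w$ has an order and a leading term with respect to the lattice $\Lambda\otimes\mathcal O_{Y,Q}$. We normalize orders so that $z$ has order one. Suppose that:

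> (∗) The minimum $\alpha$ of these orders is attained at a divisor $Q_0$ where the leading term of $w$ is proportional to $\ell$.

We claim that (4.1) then holds, with $a=m\alpha$, for all sufficiently large and divisible $m$. Let $\mathcal I$ be the ideal of the union of the other divisors $Q$. For a section $s$ of $\mathcal I\otimes\mathcal O_Y(m(tp^*H-M))$, put $\tau=\operatorname{Tr}_p(sw^m)$.

The tensor $z^{-m\alpha}sw^m$ is integral at every $Q$. Its reduction is zero at $Q\ne Q_0$, and is a multiple $\bar u_s\ell^m$ at $Q_0$. Hence
$$z^{-m\alpha}\tau\equiv e(Q_0/R)\operatorname{Tr}_{\mathbb C(Q_0)/\mathbb C(R)}(\bar u_s)\,\ell^m\pmod z .$$
For sections $s$ defined over the generic point of $R$, the residue $\bar u_s$ is arbitrary, by the Chinese remainder theorem. So the right side is a nonzero $\mathcal O$-linear function of $s$. By Serre vanishing and Castelnuovo–Mumford regularity, $p_*(\mathcal I\otimes\mathcal O_Y(m(tp^*H-M)))$ is globally generated for large divisible $m$. Some global $s$ therefore gives a nonzero right side. This proves the claim.

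Fix an ample line bundle $A_0$ such that both $A_0$ and $T_X\otimes A_0$ are globally generated.

**Case II.** Take $p=g^k$, with $k$ so large that $\frac t2p^*H-A_0$ and $\frac t2H-e^{-k}R$ are ample. Take $v\in H^0(T_X\otimes A_0)$ generically transverse to $R$, and put $w=dp(v)$.

There is only one divisor over $R$. In the source, $\partial_z=z^{-1}(z\partial_z)$. So (2.2) shows that (∗) holds with $\alpha=-e^{-k}$. Apply the trace construction with $t/2$. Then multiply by a section of $\frac{mt}2H$ that vanishes to order exactly $me^{-k}$ along $R$. This gives (4.1) with $a=0$.

**Case I.** Choose étale coordinates $z_0,y_2,\dots,y_n$ at the generic point of $g(R)=\{z_0=0\}$, and pull them back by $g$. Since $z_0$ is a unit times $z^e$, the forms $z\,dz_0/z_0,dy_2,\dots,dy_n$ are a basis of $\Lambda^\vee$. We may therefore take
$$\ell=(z_0/z)\,\partial_{z_0},\qquad \Lambda=\langle\ell,\partial_{y_2},\dots,\partial_{y_n}\rangle,\qquad \mathcal F\otimes\mathcal O=\langle z^{1-e}\ell,\partial_{y_2},\dots,\partial_{y_n}\rangle.\tag{4.2}$$

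Choose $\varepsilon>0$ with $\frac t2H-\varepsilon g^*H$ ample. Then choose $k$ with $\varepsilon h^*H-A_0$ ample, where $h=g\circ f^k$. Take a finite normal cover $q:Y\to X$ such that $h\circ q$ is Galois, with group $\mathfrak G$, and put $p=f^k\circ q$. The bundle $p^*\mathcal F=(h\circ q)^*T_X$ is $\mathfrak G$-equivariant.

For $v\in H^0(T_X\otimes A_0)$, put $w_v=q^*dh(v)$. For $\sigma\in\mathfrak G$, the conjugate $\sigma^*w_v$ is a section of $p^*\mathcal F\otimes M_\sigma$, where $M_\sigma=\sigma^*q^*A_0$. The class
$$\tfrac t2p^*H-M_\sigma=p^*(\tfrac t2H-\varepsilon g^*H)+\sigma^*q^*(\varepsilon h^*H-A_0)$$
is ample.

Let $\alpha$ be the least order of any $\sigma^*w_v$ at any $Q$ over $R$. If $\alpha<0$, then (4.2) forces a leading term of order $\alpha$ to be proportional to $\ell$. Thus (∗) holds and we are done.

Suppose that $\alpha\ge0$. Choose a prime divisor $R'$ over $R$ along which $f^k$ is unramified, and a prime divisor $Q_0\subset Y$ over $R'$. The $w_v$ generate the lattice at $Q_0$. Hence there are $v$ and a section $s$ of $q^*A_0$, nonzero along $Q_0$, such that
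$$w':=w_v/s=c_1\ell+\sum_{i\ge2}c_i\partial_{y_i},\qquad c_i\in\mathcal O_{Y,Q_0},\quad c_1\text{ a unit}.$$

Let $\sigma$ generate the inertia group of $Q_0$ in $\mathfrak G$. It fixes $z_0$, $\partial_{z_0}$ and the $\partial_{y_i}$, and it acts trivially on $\mathbb C(Q_0)$. The residue of $\sigma^*z/z$ is a primitive $e$-th root of unity $\omega\neq1$. Therefore $w'-\sigma^*w'$ reduces to $(1-\omega^{-1})c_1\ell\ne0$ at $Q_0$. The section
$$w=(\sigma^*s)\,w_v-s\,(\sigma^*w_v)\in H^0(p^*\mathcal F\otimes M_1\otimes M_\sigma)$$
has nonnegative order at every $Q$ over $R$. It thus satisfies (∗) with minimum zero. Since $tp^*H-M_1-M_\sigma$ is ample, the trace construction applies. ∎

## 5. Minimal rational tangents are linear

**Theorem 5.1.** *In the setting of Theorem B, $\mathcal C_x$ is a union of linear subspaces for general $x$.*

*Proof.* We may assume that $r<n$. Replace $f$ by an iterate that fixes every extremal ray of the Mori cone. Then $f_*$ is diagonalizable on $N_1(X)$, with real eigenvalues greater than one.

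For a general member $\gamma$, a nonzero section $\xi\in H^0(\mathbb P^1,\gamma^*\Omega_X)$ vanishes nowhere and lifts $\gamma$ to $\mathbf P=\mathbb P(T_X)$. Let $V\subset\mathbf P$ be the closure of the union of these lifts. It is irreducible and dominates $X$. By (2.4), its general fibre $V_x$ is the union of the dual varieties of the components of $\mathcal C_x$.

Call a projective variety *degenerate* if it lies in a hyperplane. By Lemma 2.6, it suffices to prove that every component of $V_x$ is degenerate. **Assume the contrary.**

### Step 1. An invariant subvariety

Let $\eta$ be the generic point of $X$. The formula
$$\Phi(x,[\xi])=\big(f(x),[(df_x^*)^{-1}\xi]\big)$$
defines a finite étale surjective endomorphism of the scheme $\mathbf P_\eta$. We identify closed subsets of $\mathbf P_\eta$ with their closures in $\mathbf P$.

Let $\Theta$ be the closure of $\bigcup_{k\ge0}\Phi^{-k}V$. Since $\Phi$ is open, $\Phi^{-1}\Theta\subset\Theta$. The descending chain $\Phi^{-k}\Theta$ stabilizes and $\Phi$ is surjective, so $\Phi^{-1}\Theta=\Theta$. Consequently $\Phi$ permutes the components of $\Theta$, and $\bigcup_{k\ge k_0}\Phi^{-k}V$ is dense in $\Theta$ for every $k_0$.

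Let $Z$ be a component of $\Theta$ containing $V$. Then $\Phi^{-j_0}Z=Z$ for some $j_0>0$. The geometric components of $Z_\eta$ are Galois conjugate, and one of them is nondegenerate. Hence there is a dense open set $U_0\subset X$ such that **no component of $Z_x$ is degenerate for $x\in U_0$.**

### Step 2. Test curves

Take $(\gamma,\xi)$ as above, and let $C$ be the normalization of a component of $\mathbb P^1\times_{X,f^k}X$. The nonzero section $\xi_C=(df^k)^*\xi$ of $\Omega_X|_C$ lifts $C\to X$ to $\mathbf P$, and
$$\deg\mathcal O_{\mathbf P}(1)|_C\le0.$$
We call $C$ a *test curve of level $k$*. Here $\gamma$ may be required to be general in a sense that depends on $k$.

Test curves of level $k$ sweep out a dense subset of every component of $\Phi^{-k}V$. So, for every $k_0$, the test curves of level at least $k_0$ that lie in $Z$ are Zariski dense in $Z$.

The class in $X$ of a test curve of level $k$ is a positive multiple of $\beta_k=(f_*)^{-k}[\gamma]$. Let $\lambda>1$ be the smallest eigenvalue occurring in the eigenvector decomposition of $[\gamma]$. Then $\lambda^k\beta_k$ converges to a nonzero class $\beta$ with $f_*\beta=\lambda\beta$.

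Test curves pass through general points of $X$, so $\beta$ is nonnegative on effective divisors. It lies in the Mori cone, so $H\cdot\beta>0$. Since $-K_X$ is big, $-K_X\cdot\beta>0$.

### Step 3. Choice of a ramification divisor

The ramification divisor $R_f\sim K_X-f^*K_X$ satisfies $R_f\cdot\beta=(\lambda-1)(-K_X\cdot\beta)>0$. Choose a component $R_0$ with $R_0\cdot\beta>0$. Let $\mathcal B$ be the set of prime divisors mapped onto $R_0$ by some $f^i$, $i\ge0$. The identity $f_*D\cdot f_*\beta=(\deg f)\,D\cdot\beta$ shows that every member of $\mathcal B$ is positive on $\beta$.

Only finitely many prime divisors fail the condition in Case I. Indeed, suppose that $P_1,\dots,P_s$ fail it. For all large $k$, the map $f^k$ is ramified along every divisor over every $P_i$, so $(f^k)^*\sum P_i\le2R_{f^k}$. Thus $2\big((f^*)^{-k}K_X-K_X\big)-\sum P_i$ is pseudo-effective. Letting $k\to\infty$ gives $s\le-2K_X\cdot H^{n-1}$.

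We now choose $R\in\mathcal B$ and $g=f^j$, with $j_0\mid j$.

- If $\mathcal B$ is infinite, choose $R$ meeting $U_0$ and satisfying the condition in Case I. Take $j$ so large that $g$ is ramified along $R$.
- If $\mathcal B$ is finite, then $f$ permutes it, because it is stable under taking preimages. Take $R=R_0$ and $j$ with $g^{-1}R=R$. This is Case II.

Use the notation $z,\Lambda,\ell$ of Section 4. Since $R\cdot\beta>0$, there are $c_0$ and $k_0\ge j$ such that
$$0<H\cdot C\le c_0\,R\cdot C\tag{5.1}$$
for all test curves of level at least $k_0$. From now on we use only those test curves, and only those lying in $Z$.

### Step 4. The geometry over $R$

Let $U$ be a small affine neighbourhood of the generic point of $R$. Put $\Lambda_U=T_U$ in Case I and $\Lambda_U=T_U(-\log R)$ in Case II. Let $Z_U$ be the normalization of the closure of $Z_\eta$ in $\mathbb P(\Lambda_U)$.

View $\ell$ as a section of $\mathcal O_{Z_U}(1)$, and consider the ideal $\mathfrak a=(z,\ell)$. Shrink $U$ so that all components of $\{z=0\}$ and of $\{z=\ell=0\}$ dominate $R$.

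**Claim 1.** *The section $\ell$ does not vanish identically on any component of $\{z=0\}$.*

In Case I this holds because $R$ meets $U_0$.

In Case II, choose a basis of $\Lambda$. The cycle $Z_\eta$ defines a morphism from $\operatorname{Spec}\mathcal O$ to a Chow variety of $\mathbb P^{n-1}$. The cycles with a degenerate component form a closed $\mathrm{GL}_n$-invariant subset of this Chow variety. Its reduced ideal pulls back to $(z^o)$ for a finite $o\ge0$, which is independent of the basis.

Base change by $g^*:\mathcal O\to\mathcal O$ multiplies $o$ by $e$. But $dg$ identifies $\Lambda$ with its base change, by (2.2). It also identifies $Z_\eta$ with its base change, because $\Phi^{-j}Z=Z$. So $o=eo$, and hence $o=0$. The special fibre therefore has no degenerate component, which proves the claim.

**Claim 2.** *A test curve $C$ meets $R$ transversally, inside $U$. At each point of intersection, its lift to $Z_U$ passes through the zero set of $\mathfrak a$.*

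Let $k$ be the level of $C$. By (2.4), $\gamma$ meets $f^k(R)$ transversally and at general points. Near a point of $C\cap R$, write $f^k$ as $(z,y)\mapsto(w,y)=(z^{e'},y)$, where $e'\ge2$. Then $\gamma$ is a graph $y=y(w)$, and $C$ is the graph $y=y(z^{e'})$, which is transverse to $R$.

Write $\xi=b_1\,dw+\sum_{i\ge2}b_i\,dy_i$. This covector is nonzero. It kills the tangent vector of $\gamma$, because $H^0(\mathbb P^1,\Omega_{\mathbb P^1})=0$. Hence some $b_i$ with $i\ge2$ is nonzero at the point. Now
$$\xi_C=e'b_1z^{e'-1}dz+\sum_{i\ge2}b_i\,dy_i .$$
In either case its value in the fibre of $\Lambda_U^\vee$ is nonzero. That value kills $\ell$, which is proportional to $\partial_z$ in Case I and to $z\partial_z$ in Case II. This proves the claim.

By the two claims and (5.1), the zero set of $\mathfrak a$ is nonempty and has pure codimension two.

### Step 5. The divisors $L$ and $E$

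Choose a projective resolution $\Gamma\to Z$ that maps to $Z_U$ over $U$, such that the strict transforms of the components of $\{z=0\}$ are smooth. In Case I, also require $\Gamma$ to map to the closure $Z'$ of $Z_\eta$ in $\mathbb P(g^*T_X)$. Let $\zeta$ be the pullback of $\mathcal O_{\mathbf P}(1)$. We use the same notation for divisors on $X$ and for their pullbacks to $\Gamma$.

- In Case I, put $L=\zeta$. The inclusion $T_X\subset g^*T_X$ shows that the pullback of $\mathcal O_{Z'}(1)$ is $L+E$, with $E$ effective.
- In Case II, the pullback of $\mathcal O_{Z_U}(1)$ is $\zeta-E_0$, with $E_0$ effective and lying over $R$. Shrink $U$ so that all components of $E_0$ dominate $R$, and take their closures in $\Gamma$. Put $L=\zeta-E_0$ and $E=0$.

In both cases $L$ is the pullback of $\mathcal O_{Z_U}(1)$ over $U$. Also $L\cdot C\le0$ for test curves meeting the locus where $\Gamma\to Z$ is an isomorphism.

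For each rational $t>0$, the tensor of Proposition 4.1 gives a section of $m(L+E+tH)$. In Case II this uses $a=0$. The section is nonzero by Claim 1. We obtain $D_t\in|L+E+tH|_{\mathbb Q}$ such that, over the generic point of $R$,
$$D_t-E=\tfrac1m\operatorname{div}\big(z^a(u\ell^m+z\tau')\big).\tag{5.2}$$
In particular $L+E$ is pseudo-effective.

In Case I, the projection $\mathbb P(g^*T_X)\to\mathbf P$ induces a finite surjection $Z'\to Z$, of degree $\delta$ say, because $\Phi^j(Z)=Z$. It pulls $\mathcal O_Z(1)$ back to $\mathcal O_{Z'}(1)$. Hence $L$ is pseudo-effective, and
$$\operatorname{vol}(L+E+t\,g^*H)=\delta\operatorname{vol}(L+tH).$$
Some multiple of $g^*H$ exceeds $H$ by an ample class on $X$. So in both cases $L$ is pseudo-effective, and there is a constant $c_1$ with
$$\operatorname{vol}(L+E+tH)\le c_1\operatorname{vol}(L+tH)\qquad\text{for all }t>0.\tag{5.3}$$

### Step 6. Test curves bound multiplicities

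On the normalized blow-up of $\mathfrak a$, write the exceptional Cartier divisor as $\sum_{i=1}^sn_iB_i$, and put $v_i=\operatorname{ord}_{B_i}/n_i$. The ideal $\mathfrak a$ has two local generators, so the fibres of this blow-up have dimension at most one. Each $B_i$ therefore dominates a component $S_i$ of the zero set of $\mathfrak a$.

Let $D\in|L+tH|_{\mathbb Q}$. Over $U$ it is the pullback of an effective ℚ-Cartier divisor on the normal variety $Z_U$. Put $\theta=\min_iv_i(D)$. The pullback of that divisor to the normalized blow-up is at least $\theta\sum n_iB_i$.

By density, there is a test curve $C$ through a point outside $\operatorname{Supp}D$ at which all our birational maps are isomorphisms. By Claim 2, $D|_C$ has order at least $\theta$ at each of the $R\cdot C$ points over $R$. With (5.1) this gives
$$\theta\,R\cdot C\le D\cdot C\le t\,H\cdot C\le c_0t\,R\cdot C .$$
Thus $\min_iv_i(D)\le c_0t$.

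For each $t$ there is then a single index $i$ with $v_i(D)\le sc_0t$ for all $D\in|L+tH|_{\mathbb Q}$. Otherwise the average of $s$ counterexamples would violate the previous bound. Fix an index $i$ that works for all $t$ in a sequence $I\subset\mathbb Q\cap(0,1)$ tending to zero.

Let $G\subset\Gamma$ be the strict transform of a component of $\{z=0\}$ containing $S_i$. Let $S\subset G$ be a prime divisor dominating $S_i$. Both $\operatorname{mult}_S$ and $v_i$ are divisorial valuations centred at the maximal ideal of the normal local ring $\mathcal O_{Z_U,S_i}$.

The Izumi–Rees theorem [Re; HS, Theorem 1.2] says that any two divisorial valuations centred at the maximal ideal of an analytically irreducible excellent local domain are bounded by constant multiples of each other. Hence there is $c_2$ with
$$\operatorname{mult}_SD\le c_2t\qquad(t\in I,\ D\in|L+tH|_{\mathbb Q}).\tag{5.4}$$

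### Step 7. The contradiction

The divisor $L$ is pseudo-effective, and it is big on the generic fibre of $\Gamma\to X$. So $L+tH$ is big for every $t>0$. Choose an ample divisor $A$ on $\Gamma$ with $A-H$ ample, and a positive integer $c_3$ with $c_3(L+H)-A$ big. For $0<t<1$, the divisor
$$(1+c_3)(L+tH)-(L+tA)=c_3(1-t)L+tH+t\big(c_3(L+H)-A\big)$$
is big, and so is ℚ-linearly equivalent to an effective divisor. Therefore (5.3) and (5.4) imply hypotheses (a) and (b) of Lemma 3.1, with one constant $c$ for all $t\in I$.

Add to $D_t$ a member of $|t(A-H)|_{\mathbb Q}$ that does not contain $S$. Lemma 3.1 then gives $\nu(D_t-E)=O(t)$ for $t\in I$. On the other hand, $S$ dominates $R$, so (5.2) and Claim 1 give
$$\nu(D_t-E)=\frac am\,\nu(z)+\big(0,\ \operatorname{ord}_S(\ell|_G)\big).$$
Since $\nu_1(z)>0$, the first coordinate shows that $a/m=O(t)$. The second then shows that $\operatorname{ord}_S(\ell|_G)=O(t)$. But this order is a fixed positive integer, because $\ell$ vanishes on $S_i$. Letting $t\to0$ gives a contradiction. ∎

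## 6. From webs to fibrations

Let $X$ be a compact Kähler manifold. A *web* is an irreducible closed analytic subset $W$ of the Grassmann bundle $\operatorname{Gr}(r,T_X)$ that is surjective and generically finite over $X$. We write $f^{-1}W$ for the finite union of webs with general fibre $df_x^{-1}(W_{f(x)})$. It has the same degree over $X$ as $W$.

Let $X_W\to X$ be the finite part of the Stein factorization of the normalization of $W$. The web defines a saturated subsheaf $\mathcal G\subset T_{X_W}$ of rank $r$.

We call $W$ a *$\mathbb P^r$-web* if it is the closure of the image of the tangent spaces to the fibres of a $\mathbb P^r$-bundle $X^\circ\to T^\circ$ under an étale map $X^\circ\to X$. Both maps are required to be meromorphic on compactifications.

**Proposition 6.1.** *Let $f$ be int-amplified, and let $W$ be a $\mathbb P^r$-web with $f^{-1}W=W$. Then $X_W\to X$ is étale, $f$ lifts to $X_W$, and $\mathcal G$ is tangent to a $\mathbb P^r$-fibration invariant under the lift.*

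*Proof.* The map $X^\circ\to X$ lifts to $X_W$. The lift is locally injective and $X_W$ is normal, so it is a local isomorphism. Hence $\mathcal G$ is a foliation whose general leaf is compact and lies in the étale locus of $X_W\to X$. This leaf is an étale image of $\mathbb P^r$, so it is isomorphic to $\mathbb P^r$. Its normal bundle is trivial.

Let $P=\{z=0\}$ be a prime divisor of $X$. Near a general point of $P$, view the sheets of $W$ as maps to $\operatorname{Gr}(r,T_X(-\log P))$. They are holomorphic after extracting a root of $z$, so they have limits along $P$. Call a sheet *tangential* if its limit does not contain the Euler line.

Let $\kappa(P)\in\mathbb Q_{\ge0}$ be the largest order in $z$ to which two distinct tangential sheets agree. Put $\kappa(P)=0$ if no two of them have the same limit. If $e_P$ is the ramification index of $f$ along $P$, then (2.2) and $f^{-1}W=W$ give
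$$\kappa(P)=e_P\,\kappa(f(P)).\tag{6.1}$$

For all but finitely many $P$, the sheets have distinct limits in $\operatorname{Gr}(r,T_X)$. The logarithmic limit of a tangential sheet maps isomorphically onto its ordinary limit. Hence $\kappa(P)=0$ for these $P$.

The set of divisors with $\kappa>0$ is thus finite, and by (6.1) it is stable under taking preimages. Any member $P$ therefore satisfies $(f^s)^*P=eP$ for some $s>0$. Here $e>1$ by (2.1), while (6.1) gives $\kappa(P)=e\kappa(P)$. This is impossible, so $\kappa$ vanishes identically.

Suppose that $X_W\to X$ is ramified along a divisor $P'$ over $P$, with local form $(u,y)\mapsto(u^e,y)$ and $e\ge2$. The foliation $\mathcal G$ is regular at a general point of $P'$. It is tangent to $P'$, since otherwise all leaves through some open set would meet $P'$. So $\mathcal G$ is a subbundle of $T(-\log P')$ that does not contain the Euler line.

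By (2.2), the sheets $\mathcal G(u,y)$ and $\mathcal G(\omega u,y)$, for a primitive $e$-th root of unity $\omega$, are tangential and have the same limit. They are distinct, because $X_W$ is bimeromorphic to $W$. This gives $\kappa(P)>0$, a contradiction. By purity of the branch locus, $X_W\to X$ is étale.

The general leaves have trivial normal bundle, so they form an open part of a component of the cycle space of $X_W$. This component is compact [Fu]. Exactly one leaf passes through a general point, so the leaves define a $\mathbb P^r$-fibration.

Finally, $df$ induces a meromorphic lift of $f$ to $X_W$ that preserves $\mathcal G$. The lift is holomorphic, because $X_W$ is normal and finite over $X$. ∎

**Proposition 6.2.** *Let $X$ and $f$ be as in Theorem B. Every $\mathbb P^r$-web $W$ given by (2.5) satisfies $f^{-s}W=W$ for some $s>0$.*

*Proof.* Let $X_k^\circ$ be a component of $X^\circ\times_{X,f^k}X$. It is étale over $X$ and proper over $T^\circ$. The tangent spaces to its fibres define a component $W'$ of $f^{-k}W$, and every component arises in this way. Let $Y$ be a connected component of a general fibre. It is a smooth projective $r$-fold with trivial normal bundle, so $K_Y=K_X|_Y$.

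The composite of $Y\to X$ with $f^k$ factors through $\mathbb P^r$, and $f^k_*$ is injective on $N_1(X)$. So all curves of $Y$ have proportional classes in $X$.

Write $-K_X\equiv\varepsilon H+\Delta$, with $\varepsilon>0$ and $\Delta$ effective, independently of $k$. Since $Y$ does not map into $\operatorname{Supp}\Delta$, we get $-K_Y\equiv aH|_Y$ with $a\ge\varepsilon$. Thus $Y$ is Fano.

By [KMM], two general points of a Fano $r$-fold lie on an irreducible rational curve whose anticanonical degree is at most a constant $d(r)$. So there is $\gamma:\mathbb P^1\to Y$ with $\gamma^*T_Y$ ample and $H\cdot\gamma\le d(r)/\varepsilon$. We have $\gamma^*T_X\cong\gamma^*T_Y\oplus\mathcal O^{n-r}$, so $\gamma$ gives a smooth point of $\operatorname{Hom}(\mathbb P^1,X)$.

Its small deformations lift to $X_k^\circ$ and lie in fibres. Along each of them, the tangent bundle of the fibre is the positive part of the pullback of $T_X$. Hence the component of $\operatorname{Hom}(\mathbb P^1,X)$ containing $\gamma$ determines $W'$.

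There are only finitely many components of bounded degree, so only finitely many webs $W'$ occur. Thus $f^{-k}W=f^{-k-s}W$ for some $k\ge0$ and $s>0$. Since $f^k$ is surjective, $W=f^{-s}W$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Theorem 5.1 and (2.5) give a $\mathbb P^r$-web $W$. By Proposition 6.2 it is invariant under an iterate of $f$. Since $X$ is simply connected, Proposition 6.1 gives $X_W=X$ and the required fibration. ∎

**Proof of Theorem A.** The two cases exclude each other, since an étale quotient of a torus contains no rational curve. If $X$ is not uniruled, then $K_X$ is pseudo-effective by Ou [Ou1], and case 1 holds by [Zh, Theorem 1.4].

Suppose that $X$ is uniruled. Its maximal rationally connected fibration [Ca] is, on a dense Zariski open set $X_0$, a proper submersion. Its fibres are rationally connected projective manifolds of positive dimension. Every rational curve meeting a very general fibre lies in that fibre, so $f$ maps very general fibres into fibres.

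The action of $f^*$ on $H^{n-1,n-1}$ is dual to that of $(\deg f)(f^*)^{-1}$ on $H^{1,1}$. By (2.1) and log-concavity of dynamical degrees, $\deg f$ exceeds all other dynamical degrees. The periodic points of such a map are Zariski dense [DNT, Theorem 1.1]. After iterating, $f$ therefore fixes a point of $X_0$. By continuity it preserves the fibre $F$ through this point.

Apply Theorem B to $f|_F$, and use density of periodic points in $F$. After iterating again, we obtain a submanifold $\Pi\cong\mathbb P^r$ with $f(\Pi)=\Pi$ and trivial normal bundle in $F$. Its normal bundle in $X$ is an extension of trivial bundles on $\mathbb P^r$, so it is trivial.

The Douady space of $X$ is therefore smooth of dimension $n-r$ at $[\Pi]$, and the nearby deformations of $\Pi$ fibre a neighbourhood of $\Pi$ over a ball. The component through $[\Pi]$ is compact [Fu]. By rigidity of $\mathbb P^r$, the universal family over a dense Zariski open subset is a $\mathbb P^r$-bundle that is étale over $X$. It defines a $\mathbb P^r$-web $W$.

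The map $f$ sends deformations sufficiently close to $\Pi$ into the fibred neighbourhood. Their images are compact and connected, so they are fibres. Hence $W\subset f^{-1}W$, and equality holds because the degrees over $X$ agree. Proposition 6.1 gives case 2, with $X'=X_W$. ∎

**Proof of Corollary C.** Let $\psi:X\to Y$ be a Mori fibre space, with general fibre $F$. A dominating family of $\psi$-contracted rational curves of least $H$-degree is a minimal family. Let $\varphi:X\dashrightarrow T$ be the $\mathbb P^r$-fibration given by Theorem B. Its fibres are contracted by $\psi$.

Suppose that $r<\dim F$. Choose a divisor on $T$ that passes through the image of a general point of $F$ but does not contain the image of $F$. Let $D$ be the closure of its preimage in the open set where $\varphi$ is a bundle. Then $D$ misses a general line in a fibre of $\varphi$, so it is numerically trivial over $Y$. But $D|_F$ is nonzero and effective, a contradiction. Thus $F\cong\mathbb P^r$.

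A Fano manifold is rationally connected. In Picard number one, every non-invertible surjective endomorphism is int-amplified. Taking $Y$ to be a point gives the last assertion. ∎

**Proof of Corollary D.** Assume that $\dim X>0$. After iterating $f$, Theorem B gives an invariant $\mathbb P^r$-fibration. Let $\mathcal G$ be its foliation. The generically invertible map $df:\mathcal G\to f^*\mathcal G$ shows that $B=f^*c_1(\mathcal G)-c_1(\mathcal G)$ is effective. So $c_1(\mathcal G)=\sum_{k\ge1}(f^*)^{-k}B$ is pseudo-effective, and hence nef.

Ou [Ou2] proved that a foliation on a projective manifold with nef first Chern class and a compact leaf is the pullback, under a locally trivial fibration $\psi:X\to Y$, of a foliation with numerically trivial canonical class. Our general leaf $\mathbb P^r$ has no nontrivial fibration and has nonzero canonical class. Hence $\psi$ is a $\mathbb P^r$-bundle and $\mathcal G=T_{X/Y}$.

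By (2.3), the nef divisor $-K_{X/Y}$ defines a contraction $\theta:X\to S$ onto a normal variety. It is finite on the fibres of $\psi$. For a projective bundle over a curve, the top self-intersection of the relative canonical class is zero. So the preimage of any irreducible curve in $Y$ has $r$-dimensional image under $\theta$. All fibres of $\psi$ thus have the same image, and $(\psi,\theta):X\to Y\times S$ is finite and surjective.

A general fibre $Y'$ of $\theta$ satisfies $K_{Y'}\equiv\psi^*K_Y|_{Y'}$, so it is étale over $Y$. As $Y$ is simply connected, $Y'\cong Y$. Hence $(\psi,\theta)$ has degree one, and $X\cong Y\times\mathbb P^r$.

Every effective divisor on $Y$ is nef, and $f$ descends to an int-amplified endomorphism of $Y$ by (2.1). Induction on the dimension proves the first assertion.

Finally, suppose that an effective divisor is negative on an extremal ray. The curves in that ray sweep out a nonempty proper closed subset. An iterate of $f$ fixes the ray, and $f_*$ is injective, so this subset is totally invariant under that iterate. Its components are totally invariant under a further iterate. This proves the second assertion. ∎

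## References

- [Ar] C. Araujo, *Rational curves of minimal degree and characterizations of projective spaces*, Math. Ann. 335 (2006).
- [ARV] E. Amerik, M. Rovinsky, A. Van de Ven, *A boundedness theorem for morphisms between threefolds*, Ann. Inst. Fourier 49 (1999).
- [Be] A. Beauville, *Endomorphisms of hypersurfaces and other manifolds*, IMRN (2001).
- [Ca] F. Campana, *Orbifolds, special varieties and classification theory: an appendix*, Ann. Inst. Fourier 54 (2004).
- [DNT] T.-C. Dinh, V.-A. Nguyên, T. T. Truong, *Equidistribution for meromorphic maps with dominant topological degree*, Indiana Univ. Math. J. 64 (2015).
- [Fu] A. Fujiki, *Closedness of the Douady spaces of compact Kähler spaces*, Publ. RIMS 14 (1978).
- [HM1] J.-M. Hwang, N. Mok, *Finite morphisms onto Fano manifolds of Picard number 1 which have rational curves with trivial normal bundles*, J. Algebraic Geom. 12 (2003).
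- [HM2] J.-M. Hwang, N. Mok, *Birationality of the tangent map for minimal rational curves*, Asian J. Math. 8 (2004).
- [HN] J.-M. Hwang, N. Nakayama, *On endomorphisms of Fano manifolds of Picard number one*, Pure Appl. Math. Q. 7 (2011).
- [HS] R. Hübl, I. Swanson, *Discrete valuations centered on local domains*, J. Pure Appl. Algebra 161 (2001).
- [Hw1] J.-M. Hwang, *Geometry of minimal rational curves on Fano manifolds*, ICTP Lect. Notes 6 (2001).
- [Hw2] J.-M. Hwang, *Base manifolds for fibrations of projective irreducible symplectic manifolds*, Invent. Math. 174 (2008).
- [JL] Z. Jiang, Y. Luo, *Varieties admitting polarized Galois endomorphisms*, arXiv:2610.05248.
- [Ke] S. Kebekus, *Families of singular rational curves*, J. Algebraic Geom. 11 (2002).
- [KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
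- [Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [KT] T. Kawakami, B. Totaro, *Endomorphisms of varieties and Bott vanishing*, J. Algebraic Geom. 34 (2025).
- [Me] S. Meng, *Building blocks of amplified endomorphisms of normal projective varieties*, Math. Z. 294 (2020).
- [MZ] S. Matsumura, G. Zhong, *Positivity of compact Kähler varieties admitting an int-amplified endomorphism*, arXiv:2609.09869.
- [Ou1] W. Ou, *A characterization of uniruled compact Kähler manifolds*, arXiv:2501.18088.
- [Ou2] W. Ou, *Foliations whose first Chern class is nef*, arXiv:2105.10309.
- [PS] K. Paranjape, V. Srinivas, *Self maps of homogeneous spaces*, Invent. Math. 98 (1989).
- [Re] D. Rees, *Izumi's theorem*, in *Commutative Algebra*, MSRI Publ. 15 (1989).
- [SZ] F. Shao, G. Zhong, *Bigness of tangent bundles and dynamical rigidity of Fano manifolds of Picard number 1* (with an appendix by J. Liu), arXiv:2311.15559.
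- [Yo] S. Yoshikawa, *Structure of Fano fibrations of varieties admitting an int-amplified endomorphism*, Adv. Math. 391 (2021).
- [Zh] G. Zhong, *Int-amplified endomorphisms of compact Kähler spaces*, Asian J. Math. 25 (2021); arXiv:1910.03856.
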